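# Discs with short boundary in Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a Calabi–Yau manifold with finite fundamental group, any finite jet of a disc at very general points is attained by a holomorphic disc of radius $R$, with area $O(\log R)$ and boundary of bounded length. The logarithm is optimal. As a consequence, the flat Calabi–Yau manifolds are the only ones whose holomorphic discs satisfy an isoperimetric inequality.

## 0. Introduction

Let $X$ be a compact Hermitian manifold. Its Ahlfors currents are the limits of normalized currents of integration on holomorphic discs, or finite unions of discs, whose boundary length is negligible compared with their area. They exist exactly when $X$ is not Kobayashi hyperbolic, that is, when the linear isoperimetric inequality fails for holomorphic discs [4]. By a theorem of Duval [3], an algebraic curve charged by such a current is rational or elliptic.

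These two cases differ in the size of the boundaries. The discs of an elliptic curve satisfy the Euclidean isoperimetric inequality. A rational curve carries discs of arbitrarily large area and bounded boundary length.

We ask on which side Calabi–Yau manifolds fall. By this term we mean connected compact Kähler manifolds with vanishing real first Chern class. The flat ones, which are the finite étale quotients of tori, are on the elliptic side. The others are expected to contain rational curves when they are projective. This is known for K3 surfaces [9] and open in general from dimension three on. It fails without projectivity, since a very general K3 surface contains no compact curve. In all cases, the points lying on rational curves belong to a countable union of proper analytic subsets.

Calabi–Yau manifolds were recently shown to be non-hyperbolic [10] (see also [8], [15]). More is known in special cases: K3 surfaces are Oka [11], and many hyperkähler manifolds have vanishing Kobayashi pseudodistance [6], [7]. These statements do not control the area or the boundary of large discs.

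We show that the rational behaviour always prevails in the absence of a flat factor, and that it does so at the points which rational curves miss. Write $D_R$ for the disc of radius $R$ and $D=D_1$. Two holomorphic maps *agree on* an effective divisor $Z=\sum d_jz_j$ if they have the same jet of order $d_j-1$ at each $z_j$.

**Theorem.** *Let $X$ be a Calabi–Yau manifold with finite fundamental group. Let $g$ be a holomorphic map from a neighbourhood of $\overline D$ to $X$, and $Z$ a nonzero finite effective divisor in $D$. Assume that no rational curve passes through a point of $g(Z)$. Then there is a constant $C$ such that, for every $R\ge2$, there is a holomorphic map $f:D_R\to X$, continuous up to the boundary, which agrees with $g$ on $Z$ and satisfies*
$$\operatorname{area}f(D_R)\le C\log R,\qquad \operatorname{length}f(\partial D_R)\le C .$$

Areas and lengths are counted with multiplicity. In a flat manifold, a disc of radius $R$ with unit derivative at the origin has area at least $\pi R^2$. For almost every K3 surface the order $\log R$ cannot be lowered (Section 3).

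**Corollary.** *For a Calabi–Yau manifold $X$, the following are equivalent:*

*i) $X$ is not flat;*

*ii) through every point of $X$ pass holomorphic discs with area tending to infinity and bounded boundary length;*

*iii) $X$ carries an Ahlfors current defined by discs of bounded boundary length.*

The proof minimizes a weighted area among discs with prescribed jets. Several ingredients come from [10]: the use of extremal discs, their boundary regularity by dilation, and their variation along a holomorphic frame which is unitary on the boundary. We reprove what we need.

The new point is that an extremal disc cannot have a long boundary. A suitable weight forces the frame to be almost unitary in a thin annulus. If the boundary were long, the disc would be almost totally geodesic there, with almost no curvature along it. We rule this out by adding to the functional a potential on $X\times X$ built from the holonomy group. Its second variation along such flat pieces has the wrong sign for a minimum.

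The theorem does not produce rational curves. The boundaries are bounded but need not be small, and we do not control how the area is distributed inside the discs.

## 1. Preliminaries

In this section $X$ is a compact Ricci-flat Kähler manifold of dimension $n$. We identify the real and holomorphic tangent bundles, so that the area of $f$ is $\int|f'|^2$. We write $J$ for the complex structure, $\mathrm{Rm}$ for the curvature tensor, and $M_r$ for the mean over the circle $|z|=r$.

**a) Discs of bounded area.**

We use the following classical facts (see [12], and [2, Lemmas 4.3.1 and 4.7.3]). The constants $a_0>0$ and $C$ depend only on $X$.

**Mean value.** *If $f:D_r\to X$ has area $a\le a_0$, then $|f'(0)|^2\le Ca/r^2$.*

**Necks.** *If $f:\{1<|z|<e^\ell\}\to X$ has area at most $a_0$, with $\ell$ large, then the image of the middle circle has length at most $Ce^{-\ell/4}$.*

**Compactness.** *Let $f_k:D\to X$ have bounded area. After extraction, $f_k$ converges locally uniformly outside a finite set of bubbling points, and the limit extends holomorphically to $D$. If $z_k$ tends to a bubbling point, then every limit of $f_k(z_k)$ lies on a rational curve.*

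**b) Unitary frames.**

Call a holomorphic disc $f:D\to X$ *regular* if its area on $\{r<|z|<1\}$ is $O(1-r)$. The mean value inequality then gives $|f'(z)|=O((1-|z|)^{-1/2})$. Hence $f$ extends continuously to $\overline D$.

By [5, Theorem 1.2], the graph of such a map has a neighbourhood in $\mathbf C\times X$ which is fibrewise biholomorphic to an open set of $\mathbf C\times\mathbf C^n$. So we can write
$$f(z)=F(z,\varphi(z)).$$
Here $\varphi:\overline D\to\mathbf C^n$ is continuous, and holomorphic inside. The map $F(z,w)$ is holomorphic near the graph of $\varphi$, and locally biholomorphic in $w$.

The means $M_r|\varphi'|^2$ increase with $r$, and regularity bounds them. Thus $\varphi'$ belongs to the Hardy space $H^2$. In particular $\varphi'\in L^4(D)$, and the boundary of $f$ has length at most $2\pi L$, where $L^2=M_1|f'|^2$.

**Lemma 1.** *Let $f$ be regular. There is an invertible holomorphic matrix $B$ on $D$, continuous and invertible on $\overline D$, with $B'\in H^2$, such that the frame $W=\partial_wF(z,\varphi)\,B$ of $f^*TX$ is unitary on $\partial D$. Its Gram matrix $N$ lies in the Sobolev space $W^{2,2}(D)$ and satisfies $\det N=1$.*

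*Proof.* This is the factorization of Wiener and Masani [13], used as in [10]. Let $h$ be the Gram matrix of $\partial_wF(z,\varphi)$ on the circle. It is positive definite and of class $W^{1,2}$.

Let $S$ be the orthogonal projection onto $H^2$. The operator $v\mapsto S(hv)$ is positive and invertible on $H^2$, so we can solve $S(hB_0)=I$. Both $hB_0$ and $B_0^*$ have only nonpositive frequencies. The Hermitian matrix $B_0^*hB_0$ is therefore constant, and it is positive definite. Multiplying $B_0$ by a constant matrix, we get $B$ with $B^*hB=I$ and $S(hB)$ constant.

It follows that $B$ is bounded. Its inverse $B^*h$ is bounded and has only nonnegative frequencies, so it extends holomorphically to $D$. If the subscript $\alpha$ denotes rotation by the angle $\alpha$, then
$$S\big(h(B_\alpha-B)\big)=S\big((h-h_\alpha)B_\alpha\big).$$
This gives $\|B_\alpha-B\|_{L^2}=O(\alpha)$, that is, $B'\in H^2$.

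Since $\varphi'$ and $B'$ are in $L^4(D)$, the Laplacian of $N$ is in $L^2(D)$. As $N=I$ on the circle, $N\in W^{2,2}(D)$. Finally $\log\det N$ is harmonic, because the metric is Ricci-flat, and it vanishes on the circle. $\square$

We write $|W|^2=\operatorname{tr}N$. The identity $\det N=1$ has two consequences. First, $|W|^2\ge n$, with equality only when $W$ is unitary. Second, $\partial_r|W|^2=0$ on $\partial D$.

We also write
$$f'=Wu .$$
Then $u\in H^2$ and $M_1|u|^2=L^2$.

Let $p_t$ be a holomorphic family of $\mathbf C^n$-valued maps, holomorphic near $\overline D$, with $p_0=0$. For small $t\in\mathbf C$ it defines discs $f_t=F(z,\varphi+Bp_t)$, whose velocity at $t=0$ is $V=W\partial_tp_t$. The pull-back of the Kähler form to the $(z,t)$-space is closed. Hence, at $t=0$,
$$\partial_t|f_t'|^2=\partial_z\langle V,f'\rangle,\qquad \partial_t\partial_{\bar t}|f_t'|^2=\partial_z\partial_{\bar z}|V|^2. \tag{1}$$

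**c) A potential on $X\times X$.**

Assume now that $X$ is not flat and that its holonomy group acts transitively on the unit sphere.

Let $\Psi$ be a smooth function on $X\times X$. Let $\gamma:[0,2]\to X$ be a geodesic, with a parallel unitary frame $(e_i)$. We denote by $\mathcal L\Psi(\gamma,y)$ the sum over $i$ of the Levi form of $\Psi$ at $(\gamma(0),\gamma(y))$ on the vector $(e_i(0),e_i(y))$. Up to a factor, this is the generator of the parallel coupling of two Brownian motions [1], but we use no probability.

**Lemma 2.** *There are $\kappa,C_1>0$ such that, for every $c\in(0,1]$, there is a smooth function $\Psi$ with the following property. If $\gamma$ has speed $cs$ and $\mathrm{Rm}(\gamma'(0),J\gamma'(0))=0$, then*
$$\int_1^2\mathcal L\Psi(\gamma,y)\,dy\ \ge\ \kappa\min(1,s)^4-C_1c\,(s+s^2).$$

*Proof.* Consider the quartic form $Q(\xi)=|\mathrm{Rm}(\xi,J\xi)|^2$. It is not identically zero, since a Kähler metric with zero holomorphic sectional curvature is flat.

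The Laplacian $\Delta=\operatorname{tr}\nabla^2$ on quartic forms is elliptic and self-adjoint. Its kernel consists of the parallel forms, and by transitivity these are the multiples of $|\xi|^4$. So there is a smooth quartic form $\Phi$ such that
$$\Delta\Phi=\kappa_0|\xi|^4-Q .$$
Averaging over the unit sphere bundle shows that $\kappa_0>0$.

Fix a small $r_0$, less than the injectivity radius. Let $\chi$ be a cut-off function equal to $1$ on $[0,r_0/2]$ and supported in $[0,r_0)$. Put
$$\Psi(x,x')=\chi(|\xi|)\,\frac{\Phi_x(\xi)}{(c^2+|\xi|^2)^2},\qquad \xi=\exp_x^{-1}x',$$
extended by zero. In the rest of the proof, the implied constants do not depend on $c$.

*Short geodesics: $cs\le r_0/4$.* Here $\xi=y\gamma'(0)$. Take a real unit vector $e$ at $\gamma(0)$. Move $\gamma(0)$ and $\gamma(y)$ along the geodesics with initial velocities $e$ and its parallel transport. Let $\xi(t)$ be the resulting vector.

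The short geodesics joining the two moving points, parametrized by $[0,1]$, have a variation field $U$. It is a Jacobi field, so its derivative along these geodesics is $O(|\xi|^2)$. Thus $\dot\xi=O(|\xi|^2)$.

The field $\nabla_tU$ vanishes at both ends. Differentiating the Jacobi equation shows that it satisfies the same equation with a right-hand side $O(|\xi|^2)$. Hence its derivative along the geodesic is $O(|\xi|^2)$ too. Commuting derivatives, we get
$$\ddot\xi=\mathrm{Rm}(e,\xi)e+O(|\xi|^2).$$
When $e$ runs through an orthonormal basis, the curvature terms add up to a Ricci term, which vanishes.

Now $4\mathcal L\Psi$ is the sum over this basis of the second derivatives of $\Psi$ in $t$. Each derivative of $\Psi$ in $\xi$ costs a factor $O((c+|\xi|)^{-1})$. Therefore
$$4\mathcal L\Psi(\gamma,y)=\frac{\Delta\Phi(\xi)}{(c^2+|\xi|^2)^2}+O(|\xi|).$$
Since $Q(\xi)=0$ and $cs\le|\xi|\le2cs$, the inequality follows.

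*Long geodesics: $cs>r_0/4$.* The Hessian of $\Psi$ at $(x,x')$ is $O((c+\operatorname{dist}(x,x'))^{-2})$. Cut $\gamma|_{[1,2]}$ into minimizing pieces of length between $r_0/8$ and $r_0/4$. On each piece, the points at distance at most $r$ from $\gamma(0)$ lie in an arc of length $2r$. So the corresponding set of $y$ has measure $O(r)$, and
$$\int_1^2|\mathcal L\Psi|\,dy=O\Big(\int_0^\infty\frac{r\,dr}{(c+r)^3}\Big)=O(1/c).$$
In the present case $1/c=O(cs^2)$, so the inequality holds after increasing $C_1$. $\square$

## 2. Proof of the theorem

All Hermitian metrics on $X$ are comparable, so we may use a Ricci-flat one [14]. The universal cover of $X$ is then a product of non-flat compact factors with holonomy $SU(k)$ or $Sp(k)$ [16]. These groups are transitive on unit spheres. It is enough to treat each component of a lift of $g$. We may therefore assume that Lemma 2 applies.

We set up an extremal problem, write down its variational inequalities, and show that they fail unless the radius is the largest one allowed.

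Let $c\in(0,1]$, to be fixed in c), and let $\Psi$ be given by Lemma 2. The letter $C$ denotes constants depending only on $X$, $g$ and $Z$. Constants written $C_c$ may also depend on $c$. None of them depends on $R$ or on the parameter $\varepsilon$ below, which is taken small in terms of $c$.

**a) An extremal disc.**

Put
$$\delta=\varepsilon^2,\qquad \sigma=\varepsilon^{-8},\qquad \tau=c/\sqrt\sigma .$$
Let $m$ be the probability measure $d\log|z|\,d\theta/2\pi\delta$ on the annulus $\{-\delta<\log|z|<0\}$. Let $\mu$ be its normalized restriction to the middle third of this annulus. Set $\rho=\max(0,1+\delta^{-1}\log|z|)$. For a disc $f:D\to X$ of finite area, define
$$P(f)=\frac1\pi\int_D(2-\rho^2)|f'|^2,\qquad \Pi(f)=\int_1^2\!\!\int\Psi\big(f(z),f(e^{i\tau y}z)\big)\,d\mu(z)\,dy .$$

Fix $R\ge2$. A pair $(\lambda,f)$, with $\lambda\in\mathbf C$ and $1\le|\lambda|\le R$, is *admissible* if $f$ agrees with $z\mapsto g(\lambda z)$ on $Z/\lambda$. We minimize
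$$\mathcal E(\lambda,f)=P(f)-\varepsilon^{-1}\Pi(f)-\sigma\log|\lambda|$$
over admissible pairs.

The minimum is attained. Indeed $\Pi$ is bounded, so a minimizing sequence has bounded area, and we can apply compactness. No bubbling occurs at the limit of $Z/\lambda$, because no rational curve meets $g(Z)$. The limit is thus admissible. Moreover $P$ is lower semicontinuous by Fatou's lemma, and $\Pi$ passes to the limit by dominated convergence.

Let $(\lambda,f)$ be a minimizer. The map $g$ is defined near $\overline D_{r_1}$ for some $r_1\in(1,2)$. Comparison with $(r_1,g(r_1z))$ shows that $|\lambda|>1$ for small $\varepsilon$, since $\sigma$ is much larger than $\varepsilon^{-1}$.

For $r<1$ close to $1$, the pair $(r\lambda,f_r)$ is then admissible, where $f_r(z)=f(rz)$. Hence
$$P(f)-P(f_r)\le\sigma\log\frac1r+\varepsilon^{-1}\big(\Pi(f)-\Pi(f_r)\big). \tag{2}$$
The right-hand side is $O(1-r)$, because $\mu$ has compact support in $D$. The weight $2-\rho^2$ is at least $1$ and is nonincreasing in $|z|$. So the left-hand side dominates $1/\pi$ times the area of $f$ on $\{r<|z|<1\}$. Thus $f$ is regular, and we have $W$, $u$ and $L$ as in 1.b).

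Put $Y=\int\rho\,|zf'|^2dm$. Divide (2) by $\log(1/r)$ and let $r\to1$. Since $\mu\le9\rho m$, we obtain
$$2L^2+4Y\le\sigma+C_c\,\varepsilon^{-1}\sqrt Y .$$
For small $\varepsilon$ this gives
$$L^2+Y\le\sigma. \tag{3}$$

The theorem reduces to the following statement.

**Fact.** *For suitable $c$ and $\varepsilon$, independent of $R$, every minimizer satisfies $|\lambda|=R$.*

Indeed, the map $z\mapsto f(z/\lambda)$ is then defined on $D_R$ and agrees with $g$ on $Z$. Its boundary has length at most $2\pi\sqrt\sigma$ by (3). Comparison with the pair $(1,g)$ gives
$$P(f)\le\sigma\log R+P(g)+2\varepsilon^{-1}\sup|\Psi|,$$
which bounds its area.

From now on we consider a minimizer with $|\lambda|<R$.

**b) Variations.**

Let $f_t$ be a family as in 1.b), with velocity $V$. Integrating (1) by parts gives, at $t=0$,
$$\partial_tP(f_t)=M_1\langle V,zf'\rangle+2\int\rho\,\langle V,zf'\rangle\,dm, \tag{4}$$
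$$\partial_t\partial_{\bar t}P(f_t)=\tfrac12M_1\big(\partial_r|V|^2\big)+\frac1\delta\Big(M_1|V|^2-\int|V|^2dm\Big). \tag{5}$$
The boundary terms are justified by $\varphi'\in H^2$ for (4), and by $N\in W^{2,2}(D)$ for (5).

*The frame is almost unitary on the annulus.* Let $b$ be the Blaschke product with divisor $Z/\lambda$, and let $d$ be its degree. Its zeros stay in a fixed compact subset of $D$, so $|b|^2\ge1-C\delta$ on the annulus.

For each vector $\mathbf e_i$ of the standard basis of $\mathbf C^n$, take $p_t=tb\,\mathbf e_i$. This gives admissible pairs with the same $\lambda$, and with velocity $bW_i$. On $\partial D$ we have $|b|=1$, $|W|^2=n$ and $\partial_r|W|^2=0$. So the sum of (5) over $i$ is
$$nd+\frac1\delta\int\big(n-|b|^2|W|^2\big)dm\ \le\ C-\frac1\delta\int|b|^2\big(|W|^2-n\big)dm .$$

The corresponding sum for $\Pi$ is $H=\int\Lambda\,d\mu$. Here $\Lambda(z)$ is the integral over $y\in[1,2]$ of the sum over $i$ of the Levi form of $\Psi$, taken at $(f(z),f(e^{i\tau y}z))$ on the vector
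$$\big((bW_i)(z),\ (bW_i)(e^{i\tau y}z)\big).$$
At a minimum, $\partial_t\partial_{\bar t}\mathcal E\ge0$. Hence
$$H+\varepsilon^{-1}\int|b|^2\big(|W|^2-n\big)dm\le C\varepsilon. \tag{6}$$

Put $\eta=\int(|W|^2-n)\,dm$. Since $\mu$ is invariant under rotations and $\mu\le3m$, every measurable set $A$ satisfies
$$\int_A|\Lambda|\,d\mu\le C_c\big(\mu(A)+\eta\big). \tag{7}$$
In particular $|H|\le C_c(1+\eta)$. For small $\varepsilon$, (6) therefore yields
$$\eta\le C_c\,\varepsilon,\qquad H\le C\varepsilon. \tag{8}$$

*The derivative is large on the annulus.* We now vary $\lambda$, which is allowed because $1<|\lambda|<R$. Near the points of $Z/\lambda$, write $f(e^tz)=F(z,\psi_t(z))$. Let $p_t$ be the polynomial of degree less than $d$ which agrees with $B^{-1}(\psi_t-\varphi)$ on $Z/\lambda e^t$.

It depends holomorphically on $t$, and $p_0=0$. The pair $(\lambda e^t,f_t)$ is admissible. Its velocity is $Wp$, where $p$ is the polynomial of degree less than $d$ which agrees with $zu$ on $Z/\lambda$.

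The first derivative of $\mathcal E$ vanishes, so
$$\sigma/2=\partial_tP-\varepsilon^{-1}\partial_t\Pi .$$
By (3), (4), (8) and the Cauchy–Schwarz inequality, the right-hand side is at most $(C\sqrt\sigma+C_c\varepsilon^{-1})\sup_D|p|$. Thus $\sup_D|p|\ge\sqrt\sigma/C$ for small $\varepsilon$.

On the other hand, Hermite's interpolation formula gives $\sup_D|p|\le C\,M_r|u|$ for every circle $|z|=r$ in the annulus. By (3) we also have $M_r|u|^2\le\sigma$. Setting $s=|u|/\sqrt\sigma$, we conclude that
$$\int s\,d\mu\ge1/C,\qquad \int s^2d\mu\le1 .$$
By Cauchy–Schwarz, the set $\{s\ge1/2C\}$ has $\mu$-measure at least $1/4C^2$. Hence
$$\int\min(1,s)^4d\mu\ge c_0, \tag{9}$$
where $c_0>0$ does not depend on $c$.

**c) End of the argument.**

Fix $c$ so that $2C_1c\le\kappa c_0/2$. Suppose that the Fact fails for this $c$. Then we have minimizers with $|\lambda|<R$ along a sequence $\varepsilon\to0$, where $R$ may depend on $\varepsilon$. We show that $H$ stays bounded below by a positive constant, which contradicts (8).

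For $z$ in the support of $\mu$, and $|\zeta|<3$, put
$$f_z(\zeta)=f(ze^{i\tau\zeta}),\qquad W_z(\zeta)=W(ze^{i\tau\zeta}).$$
Since $\tau=c\delta^2$, the points $ze^{i\tau\zeta}$ stay in the annulus, at distance at least $\delta/10$ from $\partial D$. We have $f_z'=W_zu_z$, where
$$u_z(\zeta)=i\tau ze^{i\tau\zeta}u(ze^{i\tau\zeta}).$$
By (3) and the Cauchy estimates, $|u'|\le C\sqrt\sigma\,\delta^{-3/2}$ at these points. So the oscillation of $u_z$ tends to $0$ uniformly, and $|u_z(0)|=c|z|s(z)$.

Call $z$ *good* if
$$\int_{|\zeta|<3}\big(|W_z|^2-n\big)\le\sqrt\varepsilon .$$
By (8) and Fubini's theorem, the points which are not good have $\mu$-measure tending to $0$.

Fix $K>0$. We claim that, uniformly on the good points where $s\le K$,
$$\Lambda\ge\kappa\min(1,s)^4-C_1c(s+s^2)-o(1). \tag{10}$$

To see this, take any sequence of such points. The functions $|W_z|^2$ tend to $n$ in $L^1$, and the $u_z$ are bounded. So the densities $|f_z'|^2$ are uniformly integrable. By the mean value inequality, after extraction, $f_z$ converges locally uniformly to a holomorphic map $f_\infty$. We may also assume that $s(z)$ converges to some $s_\infty$, and that $u_z$ converges to a constant vector $u_\infty$, of norm $cs_\infty$.

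The frames $W_z$ are holomorphic and bounded in $L^2$. After a further extraction they converge locally uniformly to a holomorphic frame $W_\infty$ along $f_\infty$. This frame has Gram determinant $1$ and satisfies $|W_\infty|^2=n$, so it is unitary.

A holomorphic unitary frame is parallel for the Chern connection. Therefore $f_\infty^*TX$ is flat, and $f_\infty'=W_\infty u_\infty$ is parallel. It follows that $\gamma=f_\infty|_{[0,2]}$ is a geodesic of speed $cs_\infty$, with $\mathrm{Rm}(\gamma',J\gamma')=0$.

After a last extraction, $b(ze^{i\tau\zeta})$ tends to a constant of modulus $1$. Hence $\Lambda(z)$ tends to $\int_1^2\mathcal L\Psi(\gamma,y)\,dy$, and Lemma 2 gives (10).

The points not covered by (10) have $\mu$-measure at most $K^{-2}+o(1)$. On them we use (7). Together with (9), this gives
$$H\ge\kappa c_0-2C_1c-C_cK^{-2}-o(1).$$
Let $\varepsilon\to0$, and then $K\to\infty$. We obtain $\liminf H\ge\kappa c_0/2>0$, in contradiction with (8). This proves the Fact and the theorem. $\square$

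## 3. Consequences and optimality

**a) Proof of the corollary.**

Assume i). A finite étale cover of $X$ is the product of a torus and a simply connected Calabi–Yau manifold of positive dimension [16]. So it suffices to prove ii) when $X$ is simply connected.

If the point $x$ lies on a rational curve, take multiple covers of this curve with a very small disc removed. Otherwise, apply the theorem to an immersed disc $g$ centred at $x$, with $Z=2\cdot 0$. The boundary lengths are bounded, and the areas tend to infinity with $R$. Indeed, if they stayed bounded along a sequence, the maps $z\mapsto f(Rz)$ would bubble at the origin, and $x$ would lie on a rational curve.

The implication from ii) to iii) follows by extracting a limit of the normalized currents of integration.

Finally, if $X$ is flat, its holomorphic discs lift to minimal discs in $\mathbf C^n$. These satisfy $4\pi\operatorname{area}\le\operatorname{length}^2$, which excludes iii). $\square$

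**Remark.** Any finite subset of $X$ lies on a real-analytic arc, hence on a holomorphic disc. When the fundamental group is finite, the theorem thus joins two very general points by discs of area $O(\log R)$ in which they are at Poincaré distance $O(1/R)$. In particular the Kobayashi pseudodistance vanishes.

**b) The logarithm is optimal.**

Let $X$ be a K3 surface with holomorphic $2$-form $\Omega$, and fix a norm on $H_2(X,\mathbf R)$. Call $X$ *Diophantine* if there is $k>0$ such that
$$\Big|\int_\beta\Omega\Big|\ge\|\beta\|^{-k}/C\qquad\text{for all nonzero }\beta\in H_2(X,\mathbf Z).$$
By the local Torelli theorem and the Borel–Cantelli lemma, almost every K3 surface is Diophantine. Such a surface contains no compact curve, so the theorem applies at every point.

**Proposition.** *If $X$ is Diophantine, every disc $f:D_R\to X$ with $|f'(0)|=1$ and area $a$ satisfies $\log R\le C(a+1)$.*

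*Proof.* We may assume that $a$ is finite and $R$ is large. By the mean value inequality, there is a fixed radius $r_*$ such that $f$ has area at least $a_0$ on $D_{r_*}$.

Cut $\{r_*<|z|<R\}$ into consecutive concentric annuli $A_1,\dots,A_q$, each of area $a_0$, except the last one, whose area may be smaller. Then $q\le a/a_0+1$. Let $\ell_i$ be the logarithm of the ratio of the radii of $A_i$.

Suppose that $\ell_i,\ell_j\ge\ell$, with $\ell$ large and $j\ge i+2$. By the estimate on necks, the images of the middle circles of $A_i$ and $A_j$ bound smooth discs of area $O(e^{-\ell/2})$. Use these discs to cap off the part of $f$ lying between the two circles. We obtain an integral class $\beta$.

The Kähler form has positive integral on $\beta$, so $\beta\ne0$. Moreover $\|\beta\|\le C(j-i)$. Since $\Omega$ vanishes on holomorphic curves, $|\int_\beta\Omega|\le Ce^{-\ell/2}$. The Diophantine condition then gives
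$$j-i\ge e^{\ell/2k}/C .$$
Consequently, at most $C(1+qe^{-\ell/2k})$ of the $\ell_i$ exceed $\ell$. After increasing $C$, this holds for all $\ell\ge0$.

The same argument, applied to the disc bounded by the middle circle of $A_i$, gives $\ell_i\le C\log(a+2)$. Integrating the previous count over $\ell$, we find
$$\log(R/r_*)=\sum_i\ell_i\le Cq+C\log(a+2)\le C(a+1).\qquad\square$$
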